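\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ot}{\widetilde O^+}
\newcommand{\MM}[3]{\mathcal M^{#3}_{\mathrm K3^{[#1]},#2}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\slp}{sl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cov}{cov}

\begin{document}

\title[General type and Kodaira dimension zero]{General type and Kodaira dimension zero for moduli spaces of hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the moduli spaces of polarized hyperk\"ahler varieties of K$3^{[n]}$ type with degree $2d$ and divisibility $\gamma$, for all $(n,d,\gamma)$. Each component determines a genus of binary lattices, and we compute its Kodaira dimension for all but twenty genera. Components are uniruled if $d(n-1)<6\gamma^2$. They are of general type if $d(n-1)>11\gamma^2$, with at most two exceptional genera. In between a third behaviour occurs: we exhibit an infinite series of moduli spaces with $d(n-1)=9\gamma^2$ whose Kodaira dimension is zero. The first of them parametrizes eightfolds with a split polarization of degree $6$.
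\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A hyperk\"ahler variety is of K$3^{[n]}$ type if it deforms to the Hilbert scheme of $n$ points on a K3 surface. For $n\ge2$, let $\MM{n}{2d}{\gamma}$ be the moduli space of such varieties with a primitive polarization of Beauville--Bogomolov--Fujiki degree $2d$ and divisibility $\gamma$. Its components have dimension $20$. Their Kodaira dimension is the basic obstruction to describing the general member by free parameters.

For $n=2$, these spaces are of general type when $\gamma=1$ and $d\ge12$ by Gritsenko--Hulek--Sankaran \cite{GHS10}, and when $\gamma=2$ and $d=39$ or $d\ge47$ by \cite{GHS13,BBBF}. Higher dimensions were treated by Barros--Beri--Brakkee--Flapan \cite{BBBF}. Their main theorem assumes $\gamma\ge3$, $n\ge6$ and $n\ne11,13$. It gives general type for
\begin{equation}\label{eq:old}
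d\ge 6\gamma^2\left(n+3+\sqrt{2(n-1)}\right)^2,
\end{equation}
up to one possible exceptional degree for certain $n$. They also obtain partial results for $\gamma=1,2$.

\subsection{Main results}

Write $[a,b,c]$ for the even lattice with Gram matrix $\left(\begin{smallmatrix}2a&b\\ b&2c\end{smallmatrix}\right)$. The components of $\MM{n}{2d}{\gamma}$ are indexed by the integers $0\le a\le\gamma/2$, coprime to $\gamma$, for which $d=\gamma^2t-(n-1)a^2$ with $t\in\ZZ$, see \cite[Section 3]{BBBF}. To such a component we attach the lattice
\begin{equation}\label{eq:Q}
Q=\left[n-1,\ -\frac{2a(n-1)}{\gamma},\ t\right],\qquad \Delta:=\det Q=\frac{4d(n-1)}{\gamma^2}.
\end{equation}
We call the genus of $Q$ the \emph{type} of the component.

\begin{theorem}\label{thm:gt}
Let $n\ge2$ and $\gamma\ge1$. If
\[d>\frac{11\gamma^2}{n-1},\]
then every component of $\MM{n}{2d}{\gamma}$ is of general type, except possibly those of type $[3,3,5]$ or $[2,2,7]$. The components of type $[1,1,10]$ or $[2,2,6]$ are also of general type.
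\end{theorem}

The two exceptional types have $\Delta=51$ and $52$, and neither occurs for $\gamma=1$. As an example, every component of $\MM{26}{2d}{5}$ is of general type for every $d$, whereas \eqref{eq:old} requires $d\ge195169$.

Our second result shows that the constant $11$ cannot be replaced by a number smaller than $9$.

\begin{theorem}\label{thm:zero}
Let $s\ge1$ be a sum of two coprime squares. Then $\MM{3s+1}{6s}{s}$ is non-empty, and each of its components has Kodaira dimension zero.
\end{theorem}

The first three spaces in this series are $\MM{4}{6}{1}$, $\MM{7}{12}{2}$ and $\MM{16}{30}{5}$. We know of no earlier example of a moduli space of polarized hyperk\"ahler varieties whose Kodaira dimension was shown to be neither negative nor maximal.

\begin{theorem}\label{thm:small}
Let $Y$ be a component of $\MM{n}{2d}{\gamma}$.
\begin{enumerate}
\item If $Y$ has type $[2,0,4]$, $[1,0,9]$, $[2,0,5]$, $[1,0,11]$ or $[2,2,7]$, then its Kodaira dimension is non-negative.
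\item If $d(n-1)<6\gamma^2$, or if $Y$ has type $[2,0,3]$, then $Y$ is uniruled.
\end{enumerate}
\end{theorem}

For $\gamma=1$ we have $Q=[n-1,0,d]$, and the three theorems give the following.

\begin{corollary}
Let $n\ge3$ and $d\ge2$. Then $\MM{n}{2d}{1}$ is uniruled if and only if $d(n-1)\le6$. It is of general type if $d(n-1)\ge12$.
\end{corollary}

This falls short of a complete classification. We do not determine the Kodaira dimension for the five types in Theorem \ref{thm:small}(1). We prove nothing about the following fifteen, which are all the types not covered above:
\[
\begin{gathered}
{}[1,0,6],\ [1,1,7],\ [3,3,3],\ [1,0,7],\ [2,2,4],\ [1,1,8],\ [1,0,8],\ [3,2,3],\\
[1,1,9],\ [3,1,3],\ [2,2,5],\ [2,1,5],\ [1,0,10],\ [1,1,11],\ [3,3,5].
\end{gathered}
\]

\subsection{Relation to existing literature}

Our lower bounds for the Kodaira dimension use quasi-pullbacks of the Borcherds form $\Phi_{12}$, following \cite{GHS07,GHS10,BBBF}. For $n=2$, Theorem \ref{thm:gt} recovers the results quoted above, and Theorem \ref{thm:small}(1) is contained in \cite{GHS10}. Ma \cite{Ma18} proved that only finitely many lattices fail to give general type when the group is the stable orthogonal group. The corresponding question for the larger groups arising when $\gamma=1,2$ was left open in \cite{BBBF}, and Theorem \ref{thm:gt} answers it. The dimension count in Lemma \ref{lem:mirrors} is the method of \cite{GHS08,Ma18}. The derivative in Lemma \ref{lem:sixteen} is a higher pullback in the sense of Williams \cite{Wil}.

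Eisenstein series were used to prove uniruledness in \cite{BBFW,Bar}, and Lemma \ref{lem:base} is a form of that criterion. Gritsenko \cite{Gri} obtained modular varieties of Kodaira dimension zero from forms that vanish only on the ramification divisor. The canonical form in Theorem \ref{thm:zero} has further zeros. The idea of following the poles of a modular form into the strata of an arrangement goes back to Looijenga \cite{Loo}. His Koecher principle requires all strata to have large dimension, which is not the case here.

\subsection{Ideas of the proof}

Instead of constructing a good embedding of each $Q$ in $E_8$, we multiply the quasi-pullbacks over all embeddings. Siegel's formula gives the weight of the product and shows that it vanishes on the whole ramification divisor when $\Delta\le355$. For larger $\Delta$ there is a form of small enough weight that a dimension count takes care of the remaining ramification. Only eight types then need an explicit embedding.

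For Theorem \ref{thm:zero}, a second pluricanonical form would give a modular function with poles on a known arrangement. We take its leading coefficient along at most seven successive hyperplanes, chosen greedily. This produces a form whose weight is too negative for the poles it is allowed to have.

\section{Preliminaries}

\subsection{Lattices and monodromy groups}

For an even lattice $L$ we write $D(L)=L^\vee/L$. If $L$ has signature $(2,q)$, then $\Omega(L)$ is its period domain and $\Ot(L)$ is the group of isometries that preserve $\Omega(L)$ and act trivially on $D(L)$. A \emph{root} is a vector of square $2$ in a positive definite lattice, and of square $-2$ otherwise.

With $Q$ as in \eqref{eq:Q}, put $L=U^{\oplus2}\oplus E_8(-1)^{\oplus2}\oplus Q(-1)$. Up to isometry, $L$ depends only on the genus of $Q$. By the Torelli theorem and \cite[Sections 2 and 3]{BBBF}, the component $Y$ is birational to $\Omega(L)/\Gamma_0$, where $\Gamma_0$ contains $\Ot(L)$ with index at most $2$. We set $\Gamma=\langle\Gamma_0,-1\rangle$. The ramification divisor of $\Omega(L)\to\Omega(L)/\Gamma$ is the union of the \emph{mirrors} $r^\perp$ of the reflections $\sigma_r\in\Gamma$ \cite[Corollary 2.13]{GHS07}. If such an $r$ is primitive with $r^2=-2a$, then $r/a\in L^\vee$.

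A \emph{complement} of $Q$ is the orthogonal complement $K$ of a primitive embedding $Q\hookrightarrow E_8$. By \cite{Nik}, the complements form one genus, and
\begin{equation}\label{eq:local}
K\otimes\ZZ_p\cong\big(U^{\oplus2}\oplus Q(-1)\big)\otimes\ZZ_p\qquad\text{for all }p.
\end{equation}

\subsection{Modular forms and degrees}

Unless a group is specified, modular forms are taken with respect to some subgroup of finite index. We allow rational powers of forms, since denominators can be cleared. If a meromorphic form $G$ of weight $k$ has order $\nu$ along $x^\perp$, then its \emph{leading coefficient} $G(Z)/(x,Z)^\nu|_{x^\perp}$ is a non-zero meromorphic form of weight $k+\nu$.

Let $L'$ be an even lattice of signature $(2,q)$ with $q\ge3$, containing $U^{\oplus2}$. For a divisor $H$ on $\Omega(L')$ that is invariant under a neat arithmetic group, put $\deg H=H\cdot\lambda^{q-1}/\lambda^q$. Here $\lambda$ is the Hodge bundle on the Baily--Borel compactification of the quotient. The divisor of a meromorphic form of weight $k$ has degree $k$.

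Degrees of Heegner divisors are coefficients of an Eisenstein series \cite{Kud,BK}. With $\kappa=1+q/2$, $D=D(L')$ and $\mu\in D$, this reads
\begin{equation}\label{eq:eis}
\deg\sum_{x\in\mu+L',\ x^2=-2m}x^\perp=\frac{(2\pi)^\kappa m^{\kappa-1}}{\Gamma(\kappa)\sqrt{|D|}}\,\mathfrak S
\qquad\big(0<m\in\ZZ-\mu^2/2\big),
\end{equation}
where $\mathfrak S$ is the singular series of the equation $x^2=-2m$. The Gauss sums modulo $c$ have absolute value at most $c^\kappa|D[c]|^{1/2}$, with $D[c]$ the $c$-torsion subgroup. Hence
\begin{equation}\label{eq:error}
|\mathfrak S-1|\le\sum_{c\ge2}\varphi(c)\,c^{-\kappa}\,|D[c]|^{1/2}.
\end{equation}

\subsection{The Borcherds form and quasi-pullback}

The form $\Phi_{12}$ for $\II_{2,26}$ has weight $12$ and character $\det$. It has simple zeros along the root hyperplanes and no others. Its Fourier expansion is supported on the multiples of the \emph{Weyl vectors}, which are the primitive isotropic vectors in the closed positive cone of $\II_{1,25}$ that are orthogonal to no root \cite{Bor}.

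Let $K$ be positive definite with a primitive embedding $K(-1)\subset\II_{2,26}$. Let $L_K$ be its orthogonal complement, $\Omega_K=\Omega(L_K)$, and $N(K)$ the number of pairs of roots in $K$. The quasi-pullback $F_K$ of $\Phi_{12}$ is a form for $\Ot(L_K)$ of weight $12+N(K)$ and character $\det$ \cite{BKPS,GHS07}. If $K$ is a complement of $Q$, then $L_K=L$.

Write a root of $\II_{2,26}$ as $\alpha=x+y$ with $x\in L_K^\vee$ and $y\in K^\vee$. Norms in $K^\vee$ are counted positively. Then
\[\Div F_K=\sum_{\pm\alpha,\ y^2<2}\alpha^\perp\cap\Omega_K=R_K+E_K,\]
where $R_K$ collects the terms with $y=0$. All lattices $L_K$ below contain $U^{\oplus2}$ by \cite{Nik}. By \eqref{eq:eis}, each $y\in K^\vee$ with $y^2<2$ contributes
\begin{equation}\label{eq:w}
w(K)\left(1-\tfrac12y^2\right)^{\kappa-1}\mathfrak S
\end{equation}
to the degree of this sum. Here $r=\rk K$, $\kappa=14-r/2$, $w(K)=C_r/\sqrt{\det K}$, and $C_r=(2\pi)^\kappa/2\Gamma(\kappa)$ takes the values
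\[
\begin{array}{c|cccccccc}
r&6&7&8&9&10&11&12&13\\ \hline
C_r&83.02&106.05&132.13&160.35&189.26&216.92&240.98&258.93
\end{array}
\]
The \emph{slope} $\slp(K)$ is the infimum of $k/m$ over the non-zero forms $G$ on $\Omega_K$ of weight $k$ with $\Div G\ge mR_K$.

\subsection{Pluricanonical forms}

Let $F\ne0$ be a form for $\Ot(L)$ whose character is a power of $\det$. For a primitive isotropic $e\in L$, put $M=e^\perp/e$. At this cusp $F$ has a Fourier expansion $\sum c(\ell)\exp(2\pi i(\ell,z))$. The \emph{height} $\hgt F$ is the minimum of $(\ell,v)$ over all $e$, all $\ell$ with $c(\ell)\ne0$, and all $v\in M\setminus\{0\}$ in the closed positive cone. Note that $\hgt(FF')\ge\hgt F+\hgt F'$.

\begin{proposition}\label{prop:crit}
Let $K$ be a complement of $Q$.
\begin{enumerate}
\item Suppose $F$ has weight $k$ and height at least $2m>0$, and vanishes to order at least $m$ on every mirror. Then $Y$ is of general type if $k<20m$, and has non-negative Kodaira dimension if $k=20m$.
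\item The $m$-canonical forms on a smooth projective model of $Y$ inject into the forms $G$ of weight $20m$ with $\Div G\ge mR_K$. If $\slp(K)>20$, then $Y$ is uniruled.
\end{enumerate}
\end{proposition}

\begin{proof}
The quotient $\Omega(L)/\Gamma$ has a projective toroidal compactification with canonical singularities. Its canonical class is $20\lambda$ minus half the branch divisor minus the boundary \cite{GHS07,Ma18,Ma21}. The order of a form along a boundary divisor is $\min(\ell,v)$ for a primitive translation $v$ of $\Gamma$ in the closed positive cone.

The translations in $\Ot(L)$ form the lattice $M$ \cite[Lemma 4.1]{Ma21}. As $\Gamma/\Ot(L)$ has exponent at most $2$, those in $\Gamma$ lie in $\frac12M$. The product of the $\Gamma$-translates of $F$ therefore exhibits the canonical class as $(20-k/m)\lambda$ plus an effective $\mathbb Q$-divisor. This proves (1).

The first assertion of (2) follows by pulling back to $\Omega(L)$. If the canonical class is pseudoeffective, then adding $\varepsilon\lambda$ makes it big for every $\varepsilon>0$, so $\slp(K)\le20$. The second assertion now follows from \cite{BDPP}.
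\end{proof}

\section{Kodaira dimension for large discriminant}

\subsection{Vanishing at the boundary and at the mirrors}

\begin{lemma}\label{lem:height}
Let $K$ be a complement and $N=N(K)$. Then $\hgt F_K\ge\min(N,2)$. If $K$ contains $A_2$ and $\Delta>64$, then $\hgt F_K\ge(N+2)/3$.
\end{lemma}

\begin{proof}
We may assume $N\ge1$. At a cusp we have $M\oplus K(-1)\subset\II_{1,25}$. Since $F_K$ is a Taylor coefficient of $\Phi_{12}$, it suffices to bound the integer $t=(\rho,v)$ for a Weyl vector $\rho$. Let the components of the root system of $K$ have ranks $r_i$, Coxeter numbers $h_i$, and $N_i=r_ih_i/2$ pairs of roots.

Suppose $v^2>0$. The projection of $\rho$ to the span of these roots is a regular integral weight, so its norm is at least $\sum N_i(h_i+1)/6$. As $\rho^2=0$, the projection of $\rho$ to $M\otimes\mathbb Q$ has at least this norm. Using $v^2\ge2$ and $\sum r_i\le6$, we get
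\[t^2\ge\tfrac13\sum N_i(h_i+1)\ge\tfrac19(N^2+3N).\]
Thus $t\ge1$, and $3t>N+1$ when $N\ge2$.

Suppose $v^2=0$. For a root $\alpha$ of $K$, all $\alpha+jv$ with $j\in\ZZ$ are roots. Hence $t\ne0$ and $t\nmid(\rho,\alpha)$. Moving the projection of $\rho/t$ into the fundamental alcove gives $t\ge h_i\ge2$ for all $i$. Under the additional hypotheses $\sum r_i\le5$, so $t\ge\max(3,\lceil2N/5\rceil)\ge(N+2)/3$.
\end{proof}

\begin{lemma}\label{lem:sixteen}
Suppose $\Delta>64$ and some complement $K$ has $N(K)\le4$. Then for some $m>0$ there is a form $F$ of weight at most $16m$ with $\hgt F\ge2m$ and $\Div F\ge mR_K$.
\end{lemma}

\begin{proof}
If $N(K)\ge2$, take $F_K$. Otherwise we first construct a form $F_0$ of weight $13$ and height at least $1$ that vanishes on $R_K$. For $N(K)=1$ take $F_0=F_K$.

Let $N(K)=0$, and let $y$ be a shortest non-zero vector of $K^\vee$. Hermite's bound gives $y^2\le(64/(3\Delta))^{1/6}<1$. Let $F_0$ be the derivative of $\Phi_{12}$ in the direction $y$, restricted to the cone over $\Omega(L)$. It has weight $13$ and character $\det$, so it vanishes on $R_K$. Only Weyl vectors with $(\rho,y)\ne0$ contribute to it. These do not lie in $M$, so $(\rho,v)\ge1$.

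To see that $F_0\ne0$, choose a root $\alpha=x+y$ with $x$ primitive in $L^\vee$. Any root of the primitive lattice $K(-1)+\ZZ\alpha$ is $\pm(x+y')$ with $y'\in y+K$ and $y'^2=y^2$. Then $(y-y')^2<4$, so $y'=y$. Near a general point of $x^\perp$, the form $\Phi_{12}$ is therefore a unit times $(\alpha,Z)$, and $F_0$ does not vanish there.

By \eqref{eq:local} the genus of complements represents $A_2$ locally, so some complement $K_1$ contains $A_2$. Put $N_1=N(K_1)$. If $N_1\le4$, take $F=F_{K_1}$. Otherwise take $F=F_0^{N_1-4}F_{K_1}^3$ and $m=N_1-1$, and apply Lemma \ref{lem:height}.
\end{proof}

\begin{lemma}\label{lem:mirrors}
Suppose $\Delta\ge100$. For some $m>0$ there is a non-zero form of weight $4m$ that vanishes to order at least $m$ on the union $B$ of the mirrors not defined by roots.
\end{lemma}

\begin{proof}
A component of $B$ is $x^\perp$ with $x=r/a\in L^\vee$, $x^2=-2/a$ and $a\ge2$. The class $\mu$ of $x$ is killed by $a$, which leaves at most $a^2$ possibilities.

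For $a=2$ there is at most one. Indeed, the image of $\sigma_r-1$ on $D(L)$ is then $\{0,\mu\}$. The image of $\Gamma$ in $O(D(L))$ has order at most $4$. If two classes occurred, $-1$ would act as a product of at most two such reflections. This would give $|2D(L)|\le4$ and $\Delta\le16$. Now \eqref{eq:eis} and \eqref{eq:error} yield
\[\deg B\le\frac{83.2}{\sqrt\Delta}\Big(2^{-10}+\sum_{a\ge3}a^{-8}\Big)<\frac1{100}.\]

Work with a neat group and put $V=\lambda^{20}$. By proportionality \cite{Mum}, the forms of weight $k$ have dimension $\sim Vk^{20}/20!$. On the components of $B$ the total dimension is $\sim V\deg B\cdot k^{19}/19!$. Taking leading coefficients of orders $0,\dots,m-1$, we see that the required vanishing imposes asymptotically at most $V\deg B\cdot(5^{20}-4^{20})m^{20}/20!$ conditions in weight $4m$. Since $(5/4)^{20}<87$, a non-zero solution exists. Its norm is a form for $\Ot(L)$.
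\end{proof}

\subsection{Averaging over the embeddings}

We average over the finitely many primitive embeddings $Q\hookrightarrow E_8$. Each of them identifies $D(K)$ with $D(L)$. By Siegel's formula for cosets \cite{Sie,vdB}, the mean number of vectors of admissible norm $2j$ in a fixed class of $D(K)$ is
\begin{equation}\label{eq:siegel}
\frac{4\pi^3j^2}{\sqrt\Delta}\prod_p\alpha_p,
\end{equation}
where the $\alpha_p$ are the local densities. The summand $U^{\oplus2}$ in \eqref{eq:local} gives $\alpha_p\ge1-p^{-2}$.

In particular the mean of $N(K)$ is $\overline N=2\pi^3\Delta^{-1/2}\prod\alpha_p$, with densities taken for the zero class and $j=1$. Let $\delta_k$ be $p^k$ times the proportion of $x\in Q$ with $x^2/2\equiv-1\bmod p^k$. By \eqref{eq:local} we have $\alpha_p=1+\sum_{k\ge1}p^{-2k}(\delta_k-\delta_{k-1})$, that is,
\begin{equation}\label{eq:alpha}
\alpha_p=\begin{cases}
1-\left(\frac{-\Delta}{p}\right)p^{-3}&p\nmid\Delta,\\
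1-p^{-2}&p\mid\Delta,\ \delta_1=0,\\
1+p^{-2}&p\mid\Delta,\ \delta_1\ne0,\ p\ne2,\\
(60+3\delta_2+\delta_3)/64\le35/32&p\mid\Delta,\ \delta_1\ne0,\ p=2.
\end{cases}
\end{equation}
It follows that
\begin{equation}\label{eq:mean}
\overline N\le\frac{2\pi^3}{\sqrt\Delta}\cdot\frac98\prod_{p>2}(1+p^{-2})=\frac{27\pi}{\sqrt\Delta}.
\end{equation}

\begin{proposition}\label{prop:average}
If $\overline N<8$, then $Y$ is of general type.
\end{proposition}

\begin{proof}
Suppose first that $\Delta\le355$ and that every complement has $N(K)\ge2$. Let $F$ be the product of the $F_K$ over all embeddings, say $m$ in number. Its weight is $(12+\overline N)m<20m$, and its height is at least $2m$. It vanishes to order at least $m$ on the root hyperplanes. For a mirror $x^\perp$ with $x^2=-2/a$ and $a\ge2$, we count the roots $x+y$ by \eqref{eq:siegel} with $j=1-1/a\ge1/2$. The order of $F$ along it is at least
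\[\frac{\pi^3}{\zeta(2)\sqrt\Delta}\,m=\frac{6\pi}{\sqrt\Delta}\,m\ge m.\]
So Proposition \ref{prop:crit} applies.

In the remaining cases, $\Delta>131$ and some complement has $N(K)\le4$. For $\Delta>355$ this follows from \eqref{eq:mean}. If $N(K)=0$, Hermite's bound gives $\Delta\ge4^6\cdot3/64=192$. If $N(K)=1$, the projection of $K$ orthogonal to its root has minimum at least $7/2$, so $\Delta\ge2(7/2)^5/8>131$.

Take the form of Lemma \ref{lem:sixteen}. The numerical inequality in the proof of Lemma \ref{lem:mirrors} is strict, so that lemma also holds with $4$ replaced by a slightly smaller rational number. A product of powers of the two forms then satisfies Proposition \ref{prop:crit}(1) with $k<20m$.
\end{proof}

\subsection{The remaining embeddings}

Write $\cov(K)$ for the square of the covering radius of $K$.

\begin{lemma}\label{lem:cov}
Suppose a complement $K$ has $\cov(K)<3$. If $2\le N(K)\le7$, then $Y$ is of general type. If $N(K)=8$, then its Kodaira dimension is non-negative.
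\end{lemma}

\begin{proof}
Let $x^\perp$ be a mirror with $x\in L^\vee$, $x^2=-2/a$ and $a\ge2$. The corresponding class of $D(K)$ consists of vectors of norm $2-2/a$ modulo $2$. It contains a vector $y$ with $y^2<3\le4-2/a$. Thus $x+y$ is a root, and $F_K$ vanishes on $x^\perp$. Apply Lemma \ref{lem:height} and Proposition \ref{prop:crit} with $m=1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:gt} and \ref{thm:small}(1)]
The inequality in Theorem \ref{thm:gt} means $\Delta\ge47$. By \eqref{eq:mean}, Proposition \ref{prop:average} applies for $\Delta\ge113$. Appendix \ref{app} shows that every other type in the two statements satisfies the hypothesis of Proposition \ref{prop:average} or of Lemma \ref{lem:cov}.
\end{proof}

\section{Uniruledness for small discriminant}

An \emph{extension} of $K$ is the saturation $K'$ of the lattice spanned by $K$ and a root $\alpha=x+y$ with $0<y^2<2$. The domains $\Omega_{K'}$ are the components of $E_K$. If $x$ is primitive in $L_K^\vee$, the span is already saturated and $\det K'=(2-y^2)\det K$. Otherwise $\det K'\le\frac12\det K$.

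\begin{lemma}\label{lem:base}
Let $K$ have rank $6,7,8,9$ or $10$, and determinant at most $16,28,41,62$ or $87$ respectively. Then $\slp(K)>20$.
\end{lemma}

\begin{proof}
Effective divisors have non-negative degree, so $\slp(K)\ge\deg R_K=w(K)\mathfrak S$. This exceeds $20$ by \eqref{eq:error}, using that $|D[c]|$ divides both $\det K$ and a power of $c$.
\end{proof}

\begin{lemma}\label{lem:descent}
Suppose $6\le\rk K\le9$, $N(K)\ge9$ and $w(K)\ge15$. If every extension of $K$ has slope greater than $20$, then so does $K$.
\end{lemma}

\begin{proof}
Let $G$ have weight $k<21$ and divisor $R_K+T$ with $T\ge0$. Then $\deg T<\deg E_K$, so the largest $s$ with $T\ge sE_K$ satisfies $s<1$. The form $G'=(G/F_K^s)^{1/(1-s)}$ has weight at most $k$. Its divisor is $R_K+T'$, where $T'\ge0$ omits some component $\Omega_{K'}$ of $E_K$. The leading coefficient of $G'$ along $\Omega_{K'}$ has divisor at least $R_{K'}$.

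If $\Omega_{K'}\not\subset R_K$, we conclude that $k\ge\slp(K')$. Otherwise $k\ge\slp(K')-1$. In that case $\det K'=\frac12\det K$, so $w(K')>24$ and $\slp(K')>22$. There are only finitely many orbits of extensions, so $\slp(K)>20$.
\end{proof}

\begin{corollary}\label{cor:three}
Suppose $6\le\rk K\le10$, and the root system of $K$ has full rank and at most three components. Then $\slp(K)>20$.
\end{corollary}

\begin{proof}
The hypothesis on the root system passes to extensions and implies $N(K)\ge9$. In ranks $6,\dots,10$ it bounds the determinant by $27,36,48,64,80$. Use descending induction on the rank, with Lemmas \ref{lem:base} and \ref{lem:descent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}(2)]
Lemma \ref{lem:base} and Proposition \ref{prop:crit}(2) settle $\Delta\le16$. For $\Delta=19$, the component is dominated by $\MM{2}{38}{2}$, which is unirational by \cite{IR}, see also \cite[Section 1]{BBBF}. The types $[2,2,3]$ and $[2,0,3]$ have complements $A_4A_1^2$ and $A_3A_2A_1$, so Corollary \ref{cor:three} applies. It remains to treat $[1,0,5]$ and $[1,1,6]$.

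Let $X$ be $D_4$ or $A_4$, with a fundamental weight $\omega_X$ of norm $1$ or $6/5$ respectively. In the dual of $X\oplus\bigoplus A_{n_i}$, let $\omega$ be the sum of $\omega_X$ and the first fundamental weights of the $A_{n_i}$. Let $T(X;n_1,n_2,\dots)$ be spanned by this root lattice and a vector of norm $4$ projecting to $\omega$. With $f=4-\omega^2$, its determinant is $f\det X\prod(n_i+1)$. Its dual vectors are given by a weight $\xi$ and an integer $j$, and have norm
\[\xi^2+\big(j-(\xi,\omega)\big)^2/f.\]
The two remaining types have complements $T(D_4;1)$ and $T(A_4;1)$.

The determinant grows only if this norm is below $1$. Then $\xi$ is zero or a shortest weight of a single component of type $A$. Running through these vectors, and stopping whenever Lemma \ref{lem:base} applies, leaves the following iterated extensions. Determinants are shown as subscripts.
\[
\begin{array}{c|l|l}
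\text{rank}&X=D_4&X=A_4\\ \hline
6&(1)_{20}&(1)_{23}\\
7&(1,1)_{32}&(1,1)_{36},\ (2)_{32}\\
8&(1,1,1)_{48},\ (2,1)_{44}&(1,1,1)_{52},\ (2,1)_{49}\\
9&(1,1,1,1)_{64},\ (2,1,1)_{64}&(1,1,1,1)_{64},\ (2,1,1)_{68},\ (2,2)_{66}
\end{array}
\]
All extensions of the lattices in the last row have determinant at most $87$. Apply Lemma \ref{lem:descent} row by row, from the bottom.
\end{proof}

\section{Moduli spaces of Kodaira dimension zero}

For $(n,d,\gamma)=(3s+1,3s,s)$, the components correspond to the solutions of $a^2\equiv-1\bmod s$. These exist because $s$ is a sum of two coprime squares. The lattice \eqref{eq:Q} is three times a form of determinant $4$, so $Q\cong[3,0,3]$. It has the complement $K_0=A_1^2A_2^2$, with $N(K_0)=8$ and $\cov(K_0)=7/3$.

By Lemma \ref{lem:cov} the Kodaira dimension is non-negative. By Proposition \ref{prop:crit}(2), Theorem \ref{thm:zero} then follows from the next statement.

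\begin{proposition}\label{prop:rigid}
Every form $G$ on $\Omega_{K_0}$ of weight $20m$ with $\Div G\ge mR_{K_0}$ is a constant multiple of $F_{K_0}^m$.
\end{proposition}

\subsection{The strata and their degrees}

Put $(h_1,h_2,h_3,h_4)=(2,2,3,3)$. For $l\in\{0,1,2\}^4$ let
\[K_l=\bigoplus_{b=1}^4A_{h_b+l_b-1},\qquad|l|=\sum l_b,\qquad\nu(l)=\sum h_bl_b.\]
Realize the $b$-th summand in $\ZZ^{h_b+l_b}$, with the summand of $K_0$ occupying the first $h_b$ coordinates. We call these coordinates \emph{old}. For a set $I$ of coordinates, let $\bar e_I$ be the projection of its indicator vector to the sum-zero hyperplane. Every component of a vector $y\in K_l^\vee$ with $y^2<2$ has this form.

A root of $\II_{2,26}$ is \emph{mixed} if it neither lies in $K_0$ nor is orthogonal to $K_0$. Suppose $K_l\supset K_0$ is primitively embedded, and consider the hyperplanes cut on $\Omega_{K_l}$ by the mixed roots $\alpha=x+y$. For some component $\bar e_I$ of $y$, the set $I$ contains some but not all of the old coordinates. We split the degree of these hyperplanes as follows:
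\begin{itemize}
\item $X_b$ comes from $y=\pm\bar e_k$, with $k$ an old coordinate of summand $b$;
\item $X_b'$ comes from the other $y$ supported on summand $b$;
\item $J$ comes from the $y$ supported on several summands.
\end{itemize}
Let $\eta$ be the part of $\sum(X_b+X_b')$ that comes from roots with $x$ imprimitive in $L_{K_l}^\vee$.

We work up to the symmetries $1\leftrightarrow2$ and $3\leftrightarrow4$. Call $l$ \emph{terminal} if it is $(2,1,2,1)$, $(1,1,2,2)$, $(2,0,2,2)$ or $(2,2,2,1)$.

\begin{lemma}\label{lem:numerics}
Suppose $|l|\le6$ or $l=(2,2,2,1)$. Then:
\begin{enumerate}
\item $X'_b+J+\eta<h_b$ if $l_b\ge1$;
\item $X_b+X_b'+J+\eta<2h_b$ if $l_b=2$;
\item $\sum(X_b+X_b')+J<\nu(l)$ if $l$ is terminal.
\end{enumerate}
\end{lemma}

\begin{proof}
In all cases \eqref{eq:error} gives $|\mathfrak S-1|<0.017$. We first evaluate \eqref{eq:w} with $\mathfrak S=1$. Put $w=w(K_l)$ and $e=10-|l|/2$. Counting the sets $I$ gives
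\[
\begin{array}{c|cccccc}
(h_b,l_b)&(2,0)&(2,1)&(2,2)&(3,0)&(3,1)&(3,2)\\ \hline
X_b/w&2(3/4)^e&4(2/3)^e&4(5/8)^e&6(2/3)^e&6(5/8)^e&6(3/5)^e\\
X_b'/w&0&0&4(1/2)^e&0&6(1/2)^e&18(2/5)^e
\end{array}
\]
The sum $J$ is computed in the same way. Summand $b$ has $\binom ui$ vectors $\bar e_I$ of norm $i(u-i)/u$, where $u=h_b+l_b$ and $0<i<u$. Writing $Y_b=X_b+X_b'$, we obtain the following upper bounds for $|l|\ge6$.
\[
\begin{array}{cc|cccc|c|cc}
l&\det K_l&Y_1&Y_2&Y_3&Y_4&J&\text{sum}&\nu(l)\\ \hline
(2,1,2,1)&240&2.81&3.65&3.08&4.21&0.44&14.19&15\\
(1,1,2,2)&225&3.77&3.77&3.18&3.18&0.58&14.48&16\\
(2,0,2,2)&200&3.08&4.55&3.37&3.37&0.82&15.19&16\\
(2,2,2,1)&320&3.37&3.37&3.82&5.06&0.47&16.09&17\\
(2,2,1,1)&256&2.72&2.72&4.08&4.08&0.31&&\\
(2,2,2,0)&240&2.81&2.81&3.08&5.47&0.47&&
\end{array}
\]
In these six cases we also have $X_b'\le0.96$.

For $|l|\le5$ we have $w\le19$ and $e\ge7.5$. At $e=7.5$, the contribution of a pair of summands to $J/w$ decreases as their ranks grow. For the pairs $A_1A_1$, $A_1A_2$, $A_1A_3$, $A_2A_2$, $A_2A_3$ it is at most
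\[0.0221,\quad0.0169,\quad0.0106,\quad0.0096,\quad0.0048.\]
Three or more summands contribute less than $0.0001$ in total. This gives:
\begin{itemize}
\item if $(h_b,l_b)=(2,1)$, then $J\le1.52$;
\item if $(h_b,l_b)=(2,2)$, then $X_b'\le0.42$, $Y_b\le2.66$ and $J\le1.22$;
\item if $h_b=3$, then $X_b'\le0.63$ and $J\le1.90$, and moreover $Y_b\le2.83$ when $l_b=2$.
\end{itemize}

Finally, by \eqref{eq:eis} the vectors $x$ divisible by $c$ contribute at most $|D[c]|c^{-2e}$ times the main term, up to the factor $\mathfrak S$. For $c=2$ this proportion is at most $2^{-10}$, and the terms with $c\ge3$ total less than $10^{-5}$. For $|l|\le5$ the first bound improves to $2^{-11}$, and the total degree is at most $12+N(K_l)\le36$. Hence $\eta<0.02$. Multiplying the bounds above by $1.017$ and adding $0.02$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}

Suppose the modular function $f_0=G/F_{K_0}^m$ is not constant. By the Koecher principle it has poles, and they lie on $E_{K_0}$. Let $p_1>0$ be minimal with $\Div f_0+p_1E_{K_0}\ge0$. This divisor omits some component $\Omega_{K'}$ of $E_{K_0}$. Restricting the weight $20$ form $f_0^{1/p_1}F_{K_0}$ to it gives $\slp(K')\le20$. Here $\Omega_{K'}\not\subset R_{K_0}$, because $K_0^\vee$ has no vector of norm $3/2$. By Corollary \ref{cor:three} and Lemma \ref{lem:base}, $K'$ is therefore some $K_l$ with $|l|=1$.

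\smallskip\noindent\emph{Construction of a flag.}
We build primitive lattices $K_0=K^{(0)}\subset K^{(1)}\subset\cdots$, where $K^{(1)}=K'$, $K^{(i)}\cong K_{l^{(i)}}$ and $|l^{(i)}|=i$. Call a mixed root \emph{admissible at stage $i$} if its decomposition $x+y$ with respect to $K^{(i)}$ satisfies two conditions:
\begin{itemize}
\item $x$ is primitive;
\item $y=\pm\bar e_k$ for an old coordinate $k$ of a summand $b$ with $l^{(i)}_b\le1$.
\end{itemize}
Such a root is also admissible at every earlier stage.

Put $\nu_i=\nu(l^{(i)})$ and $p_0=p_1$. At stage $i$ we will have numbers $p_1\ge\dots\ge p_{i+1}\ge0$ and a non-zero meromorphic form $f_i$ on $\Omega_{K^{(i)}}$ of weight $-\sum_{j=1}^ip_j(\nu_j-\nu_{j-1})$, such that
\begin{equation}\label{eq:poles}
\Div f_i+\sum_{\pm\alpha}p(\alpha)\,\alpha^\perp\ge0.
\end{equation}
The sum runs over the mixed roots outside $K^{(i)}$. If $\alpha$ is admissible at stage $i$, then $p(\alpha)=p_{i+1}$. Otherwise $p(\alpha)=p_j$, where $j$ is the first stage at which $\alpha$ is not admissible. Moreover, if $p_{i+1}>0$, the divisor \eqref{eq:poles} will omit the hyperplane of some admissible root $\alpha$. We have just arranged all this for $i=0$.

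Given such an $\alpha$, belonging to summand $b$, let $K^{(i+1)}$ be spanned by $K^{(i)}$ and $\alpha$. This lattice is primitive and has one more coordinate in summand $b$. It contains exactly $h_b$ new pairs of mixed roots, all admissible at stage $i$. So $f_i$ has a pole of order $h_bp_{i+1}$ along $\alpha^\perp$, and we let $f_{i+1}$ be its leading coefficient.

Restricting \eqref{eq:poles} to $\alpha^\perp$ gives the inequality for stage $i+1$ with $p_{i+2}=p_{i+1}$. We now decrease $p_{i+2}$ to the smallest non-negative value for which it still holds. The hyperplanes involved form finitely many orbits. So if $p_{i+2}>0$, the hyperplane of an admissible root is again omitted.

We stop at the first stage $c\ge1$ at which $p_{c+1}=0$ or $l^{(c)}$ is terminal. The two non-terminal tuples with $|l|=6$ can only be followed by $(2,2,2,1)$. Hence Lemma \ref{lem:numerics} applies to $l=l^{(c)}$.

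\smallskip\noindent\emph{Taking degrees.}
Let $d_*$ be the degree on $\Omega_{K^{(c)}}$ of the hyperplanes of all mixed roots outside $K^{(c)}$. Let $d_j$ be the part that comes from roots not admissible at stage $j$. Taking the degree of \eqref{eq:poles} and summing by parts gives
\begin{equation}\label{eq:abel}
0\le p_{c+1}(d_*-\nu_c)+\sum_{j=1}^c(p_j-p_{j+1})(d_j-\nu_j).
\end{equation}

Consider a mixed root whose decomposition at stage $c$ has $x$ primitive and $y$ supported on summand $b$. If $l_b^{(j)}=0$, it is admissible at stage $j$, because $h_b\le3$. If $l_b^{(j)}=1$, the same holds provided it is counted in $X_b$. Therefore
\[d_j\le J+\eta+\sum_{l_b^{(j)}=1}X_b'+\sum_{l_b^{(j)}=2}(X_b+X_b').\]
For $j\ge1$ we have $l^{(j)}\ne0$, so parts (1) and (2) of Lemma \ref{lem:numerics} give $d_j<\nu_j$. If $p_{c+1}>0$, part (3) gives $d_*<\nu_c$.

The coefficients $p_{c+1}$ and $p_j-p_{j+1}$ in \eqref{eq:abel} are non-negative and add up to $p_1>0$. The right-hand side is therefore negative, a contradiction. This proves Proposition \ref{prop:rigid} and Theorem \ref{thm:zero}. \qed

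\appendix
\section{Root counts and embeddings for small discriminant}\label{app}

We evaluate \eqref{eq:alpha} for $p\le7$ and for $p\mid\Delta$, and bound the product of the other factors by $1.002$. This gives $\overline N<7.8$ for $[1,1,10]$ and $[2,2,6]$. For $47\le\Delta\le112$ we obtain the following upper bounds. They hold for every type other than $[3,3,5]$ and those in the table of embeddings below.
\[
\begin{array}{c|cccccccccccc}
\Delta&47&48&55&56&60&63&64&68&71&72&75&76\\
\overline N&7.7&7.6&7.9&7.97&7.5&7.6&7.6&7.8&6.3&6.8&7.5&7.4\\ \hline
\Delta&79&80&83&84&87&88&91&92&95&96&99&\ge100\\
\overline N&6.4&7.7&7.6&7.8&6.7&7.8&7.9&7.1&5.7&7.7&7.8&7.5
\end{array}
\]

The next table gives bases of primitive copies of $Q$ in the standard coordinates of $E_8$, together with the root system $R$ of the complement $K$.

\begin{center}
\begin{tabular}{cclllc}
\toprule
$\Delta$&$Q$&$v_1$&$v_2$&$R$&$N(K)$\\ \midrule
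48&$[3,0,4]$&$\frac12(1,1,1,1,1,1,-3,-3)$&$\frac12(3,3,3,-1,-1,-1,1,1)$&$A_2^2A_1$&7\\
51&$[1,1,13]$&$\frac12(1,1,1,1,1,1,1,1)$&$(2,2,2,-2,-2,-2,1,1)$&$A_2^2A_1$&7\\
52&$[1,0,13]$&$(0,0,1,-1,0,0,0,0)$&$(2,2,1,1,4,0,0,0)$&$A_3A_1$&7\\
59&$[1,1,15]$&$(0,0,1,-1,0,0,0,0)$&$(2,2,3,2,3,0,0,0)$&$A_3A_1$&7\\
60&$[3,0,5]$&$(1,1,2,0,0,0,0,0)$&$(0,0,0,3,1,0,0,0)$&$A_3A_1$&7\\
67&$[1,1,17]$&$(0,0,1,-1,0,0,0,0)$&$(2,2,4,3,1,0,0,0)$&$A_3A_1$&7\\
72&$[2,0,9]$&$(0,0,0,0,2,0,0,0)$&$(2,2,3,1,0,0,0,0)$&$A_3A_1$&7\\
75&$[5,5,5]$&$(0,0,0,0,0,0,3,-1)$&$\frac12(3,3,3,-1,-1,-1,3,-1)$&$A_2^2$&6\\ \midrule
32&$[2,0,4]$&$(1,1,-1,-1,0,0,0,0)$&$(1,1,1,1,2,0,0,0)$&$A_3A_1^2$&8\\
36&$[1,0,9]$&$(1,1,0,0,0,0,0,0)$&$(0,0,1,1,4,0,0,0)$&$A_3A_1^2$&8\\
36&$[3,0,3]$&$(2,1,1,0,0,0,0,0)$&$(0,0,0,2,1,1,0,0)$&$A_2^2A_1^2$&8\\
40&$[2,0,5]$&$(0,0,0,0,2,0,0,0)$&$(1,1,2,2,0,0,0,0)$&$A_3A_1^2$&8\\
44&$[1,0,11]$&$(1,1,0,0,0,0,0,0)$&$(0,0,3,3,2,0,0,0)$&$A_3A_1^2$&8\\
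52&$[2,2,7]$&$(1,1,-1,-1,0,0,0,0)$&$(2,2,1,1,2,0,0,0)$&$A_3A_1^2$&8\\
\bottomrule
\end{tabular}
\end{center}

It remains to check that $\cov(K)<3$ in each row. Let $P$ be the projection of $K$ orthogonal to $R$. Then $\det P=\Delta/\det R$ and $\cov(K)\le\cov(R)+\cov(P)$. The values of $\cov$ on $A_1,A_2,A_3$ are $\frac12,\frac23,1$.

If $P$ has rank one, then $\cov(P)=\frac14\det P$. If $P$ has rank two, its minimum $b$ satisfies $4-\cov(R)\le b\le(\frac43\det P)^{1/2}$, and $\cov(P)\le\frac14(b+\det P/b)$. These bounds suffice in every row except $\Delta=72$. There $P$ has Gram matrix $\left(\begin{smallmatrix}5/2&1\\1&4\end{smallmatrix}\right)$, so $\cov(P)=5/4$ and $\cov(K)\le11/4$.

\begin{thebibliography}{BDPP13}

\bibitem[Bar25]{Bar} I. Barros, \emph{A simple criterion for the uniruledness of an orthogonal modular variety}, arXiv:2503.16201.

\bibitem[BBBF]{BBBF} I. Barros, P. Beri, E. Brakkee, L. Flapan, \emph{Kodaira dimension of moduli spaces of hyperk\"ahler varieties}, arXiv:2212.12586.

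\bibitem[BBFW]{BBFW} I. Barros, P. Beri, L. Flapan, B. Williams, \emph{Cones of Noether--Lefschetz divisors and moduli spaces of hyperk\"ahler manifolds}, arXiv:2407.07622.

\bibitem[vdB49]{vdB} F. van der Blij, \emph{On the theory of quadratic forms}, Ann. of Math. 50 (1949), 875--883.

\bibitem[Bor95]{Bor} R. E. Borcherds, \emph{Automorphic forms on $O_{s+2,2}(\mathbf R)$ and infinite products}, Invent. Math. 120 (1995), 161--213.

\bibitem[BKPS98]{BKPS} R. E. Borcherds, L. Katzarkov, T. Pantev, N. I. Shepherd-Barron, \emph{Families of K3 surfaces}, J. Algebraic Geom. 7 (1998), 183--193.

\bibitem[BDPP13]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013), 201--248.

\bibitem[BK01]{BK} J. H. Bruinier, M. Kuss, \emph{Eisenstein series attached to lattices and modular forms on orthogonal groups}, Manuscripta Math. 106 (2001), 443--459.

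\bibitem[Gri10]{Gri} V. Gritsenko, \emph{Reflective modular forms in algebraic geometry}, arXiv:1005.3753.

\bibitem[GHS07]{GHS07} V. Gritsenko, K. Hulek, G. K. Sankaran, \emph{The Kodaira dimension of the moduli of K3 surfaces}, Invent. Math. 169 (2007), 519--567.

\bibitem[GHS08]{GHS08} V. Gritsenko, K. Hulek, G. K. Sankaran, \emph{Hirzebruch--Mumford proportionality and locally symmetric varieties of orthogonal type}, Doc. Math. 13 (2008), 1--19.

\bibitem[GHS10]{GHS10} V. Gritsenko, K. Hulek, G. K. Sankaran, \emph{Moduli spaces of irreducible symplectic manifolds}, Compos. Math. 146 (2010), 404--434.

\bibitem[GHS13]{GHS13} V. Gritsenko, K. Hulek, G. K. Sankaran, \emph{Moduli of K3 surfaces and irreducible symplectic manifolds}, in: Handbook of moduli I, Int. Press, 2013, 459--526.

\bibitem[IR01]{IR} A. Iliev, K. Ranestad, \emph{K3 surfaces of genus 8 and varieties of sums of powers of cubic fourfolds}, Trans. Amer. Math. Soc. 353 (2001), 1455--1468; addendum, C. R. Acad. Bulgare Sci. 60 (2007), 1265--1270.

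\bibitem[Kud03]{Kud} S. Kudla, \emph{Integrals of Borcherds forms}, Compos. Math. 137 (2003), 293--349.

\bibitem[Loo03]{Loo} E. Looijenga, \emph{Compactifications defined by arrangements II: locally symmetric varieties of type IV}, Duke Math. J. 119 (2003), 527--588.

\bibitem[Ma18]{Ma18} S. Ma, \emph{On the Kodaira dimension of orthogonal modular varieties}, Invent. Math. 212 (2018), 859--911.

\bibitem[Ma21]{Ma21} S. Ma, \emph{Irregular cusps of orthogonal modular varieties}, arXiv:2101.02950.

\bibitem[Mum77]{Mum} D. Mumford, \emph{Hirzebruch's proportionality theorem in the noncompact case}, Invent. Math. 42 (1977), 239--272.

\bibitem[Nik80]{Nik} V. V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980), 103--167.

\bibitem[Sie35]{Sie} C. L. Siegel, \emph{\"Uber die analytische Theorie der quadratischen Formen}, Ann. of Math. 36 (1935), 527--606.

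\bibitem[Wil21]{Wil} B. Williams, \emph{Higher pullbacks of modular forms on orthogonal groups}, Forum Math. 33 (2021), 631--652.

\end{thebibliography}
\end{document}
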